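\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{que}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\hO}{\widehat{O}}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title[Decompositions That Are Not Manifold Factors]{An $(n-2)$-Dimensional Decomposition of $\mathbb{R}^n$ That Is Not a Codimension One Manifold Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For every $n\geq 5$ we construct a cell-like decomposition $G$ of $\R^n$ with $n$-dimensional quotient such that: (1) the image of the nondegenerate elements has dimension $n-2$; (2) the closure of this image has dimension $n-1$; and (3) $(\R^n/G)\times\R$ is not a manifold. This answers a question of Halverson and Repov\v s. Neither dimension can be lowered, so the two classical dimension criteria for codimension one manifold factors are both sharp.
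\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine how small the singular set of a cell-like decomposition of an $n$-manifold, $n\geq5$, must be in order to guarantee that the quotient $X$ is a \emph{codimension one manifold factor}, that is, that $X\times\R$ is a manifold. By the \emph{singular set} we mean the image in $X$ of the nondegenerate elements. Two criteria have been known since the work of Cannon, Bryant and Lacher \cite{CBL} and Daverman \cite{Dav81}. It suffices that the singular set have dimension at most $n-3$, or that its closure have dimension at most $n-2$.

Halverson and Repov\v s asked whether it also suffices that the singular set have dimension $n-2$ \cite[Question 10.1]{HR}. They later singled this out as the most tractable open case of the Generalized R.~L.~Moore Problem \cite[Question 6.1]{HRsurvey}. We show that the answer is no, even when the singular set is nowhere dense.

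\begin{thm}\label{main}
For every $n\geq5$ there is a cell-like upper semicontinuous decomposition $G$ of $\R^n$, whose nondegenerate elements lie in a compact set, such that:
\begin{enumerate}
\item $\R^n/G$ is a generalized $n$-manifold;
\item the singular set has dimension $n-2$, and its closure has dimension $n-1$; and
\item $(\R^n/G)\times\R$ is not a manifold.
\end{enumerate}
\end{thm}

The example comes from an inverse limit of manifolds. If two singular spheres are disjoint in $X\times\R$, then wherever their projections to $X$ meet, one of them lies above the other. We arrange that this ordering descends from each stage of the inverse limit to the preceding stage, until it becomes absurd. The descent works because local fundamental groups are generated by torsion, and a cyclic symmetry of finite order cannot move anything upward.

The descent requires singular disks to be very large, whereas a small singular set requires them to have small intersections. We reconcile these demands by offering every disk, at every stage, a choice between two ways of being large. Either choice suffices for the descent, but two disks that choose differently have no common point on a prescribed graph.

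\section{Decompositions and Manifold Factors}

We use the terminology of \cite{Davbook}. A decomposition is \emph{$k$-dimensional} if its singular set has dimension at most $k$, and \emph{closed $k$-dimensional} if the closure of its singular set does. For $n\geq4$, each of the following implies that a finite-dimensional cell-like image of an $n$-manifold is a codimension one manifold factor:
\begin{itemize}
\item The disjoint arc-disk property \cite{Dav81}, which holds for
 \begin{itemize}
 \item $(n-3)$-dimensional and closed $(n-2)$-dimensional decompositions (see \cite{CBL} and \cite[Section 5.1]{HRsurvey})
 \item decompositions of $\R^n$ into convex sets \cite{HRconvex}
 \end{itemize}
\item The piecewise disjoint arc-disk property \cite{HRpiece}
\item The crinkled or fuzzy ribbons property \cite{HR}
\item The disjoint concordances property \cite{DHconc}, or equivalently the disjoint topographies property \cite{HR}
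\end{itemize}
The last condition is also necessary. Generalized manifolds in which singular disks are forced to be large were constructed by Daverman and Walsh \cite{DW}. Their ghastly spaces are the closest ancestors of our examples, but they are manifold factors.

We recall some standard facts \cite{Davbook,Lacher}. A finite-dimensional cell-like image of a manifold is a generalized manifold, and in particular an ANR. A cell-like map of compact ANRs is an $\varepsilon$-homotopy equivalence over its target for every $\varepsilon>0$. A uniform limit of such maps is cell-like. If $g$ is a $UV^1$ map of compact ANRs, then maps of $2$-complexes lift approximately through $g$, and $g^{-1}(V)\to V$ induces isomorphisms on $\pi_0$ and $\pi_1$ for every open set $V$.

We need two deeper theorems. The first is due to Edwards \cite{Edwards}; see \cite{Davbook}, and \cite{DH5} for $n=5$.

\begin{thm}[Cell-like Approximation Theorem]\label{edwards}
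A cell-like map of a closed $n$-manifold, $n\geq5$, onto a finite-dimensional space with the disjoint disks property can be approximated by homeomorphisms.
\end{thm}

The second is a special case of the controlled Bestvina--Walsh theorem of Bryant, Ferry and Mio \cite{BFM}. Given a map $p:B\to Y$, a size is measured \emph{over $Y$} by first mapping to $Y$.

\begin{thm}[$UV^1$ Approximation Theorem]\label{uv}
There is a constant $c_*$ with the following property. Let $M$ be a closed connected manifold of dimension at least $5$, let $B$ be a finite polyhedron, and let $p:B\to Y$ be a map to a metric space. Then every $\varepsilon$-homotopy equivalence $M\to B$ over $Y$ is $c_*\varepsilon$-homotopic over $Y$ to a $UV^1$ map.
\end{thm}

The idea of building generalized manifolds from sequences of controlled equivalences and $UV^1$ approximations comes from \cite{BFMW}.

From now on $n\geq5$, and $M=S^2\times S^{n-2}$ has the product metric and its standard PL structure. Let $\pr:M\to S^2$ be the projection. The \emph{degree} of a map $f:S^2\to M$ is the degree of $\pr\circ f$. We write $B(A,r)$ for the open $r$-neighborhood of a point or a set $A$.

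\section{Layerings}

We begin by recording the part of a pair of disjoint topographies that will survive from one stage to the next.

\begin{defn}
Let $u_1,u_2:S^2\to Y$ be maps to a metric space, let $C\subset Y$, and let $\delta>0$. A pair $(a,b)\in S^2\times S^2$ \emph{lies over} $y\in Y$ if $u_1(a),u_2(b)\in B(y,\delta)$. A \emph{$\delta$-layering of $(u_1,u_2)$ over $C$} is a locally constant function $s$, with values $\pm1$, on the set of pairs lying over points of $C$, such that no two pairs $(a,b),(a',b')$ over the same point of $C$ satisfy
\begin{equation}\label{alt}
s(a,b)=s(a',b')=1,\qquad s(a,b')=s(a',b)=-1.
\end{equation}
\end{defn}

If $\tau_1,\tau_2:S^2\to\R$ are continuous and $\tau_1(a)\ne\tau_2(b)$ for all pairs over points of $C$, then the sign of $\tau_1(a)-\tau_2(b)$ is a layering. Note also that a $\delta$-layering restricts to a $(\delta/2)$-layering of any maps within $\delta/2$ of $u_1,u_2$.

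We compare values of a layering by a form of the mountain climbing theorem (cf. \cite{Whittaker}). Let $I=[0,1]$.

\begin{lem}[Climbing Lemma]\label{climb}
If $u,v:I\to I$ are maps that fix $0$ and $1$, then $(0,0)$ and $(1,1)$ lie in one component of $\{(x,y):u(x)=v(y)\}$.
\end{lem}

\begin{proof}
Otherwise, by unicoherence, some connected subset of $I^2$ on which $u(x)\neq v(y)$ separates these corners. It meets both boundary arcs between them. But $u(x)-v(y)$ is nonnegative on one arc and nonpositive on the other.
\end{proof}

The next lemma discards the one-dimensional parts of a singular sphere. The function $e$ in it need not be continuous.

\begin{lem}[Trimming Lemma]\label{trim}
Let $f:S^2\to M$ have nonzero degree and let $E\subset S^2$ be a compact polyhedron. Suppose that $f$ maps $\overline{S^2-E}$ piecewise linearly into a simplicial graph in $M$ whose edges have diameter at most $\varepsilon$. Then there are a map $f^*:S^2\to M$ of nonzero degree and a function $e:S^2\to E$ such that:
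\begin{enumerate}
\item $d(f^*(x),fe(x))\leq2\varepsilon$ for all $x$; and
\item every point has a neighborhood $V$ such that any two points of $e(V)$ are joined by a path whose $f$-image has diameter at most $5\varepsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a generic point in each edge. The preimage of these points in $\overline{S^2-E}$ is a compact $1$-manifold $\Lambda$ with boundary in $E$. The components of $\Lambda$ that miss $E$ are circles. Collapsing each of these circles to a point gives a tree of spheres, on one of which the map induced by $f$ has nonzero degree. Let $f^*$ be the map on that sphere. The sphere is obtained from a connected surface $Q\subset S^2$ by collapsing its boundary circles.

Consider the closures $R$ of the components of $Q-(E\cup\Lambda)$. Each $f(R)$ lies in the star of a vertex. Each $R$ meets $E$, for otherwise $R=Q$ and $f^*$ would be null-homotopic. Put $e(x)=x$ for $x\in Q\cap E$. For any other $x$, choose an $R$ containing $x$, or containing the circle that $x$ represents, and choose $e(x)\in R\cap E$. This gives (1). A small neighborhood of $x$ meets only those $R$ that contain $x$, and this gives (2).
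\end{proof}

\section{Acyclic Complexes}

In this section we construct a homological copy of $M$ in which planar surfaces are essentially one-dimensional. All complexes are finite polyhedra, and mapping cylinders are taken in the PL category.

Call a connected aspherical complex \emph{good} if it admits a $\pi_1$-injective map to an acyclic aspherical complex. There is a noncontractible acyclic aspherical complex $H$ (see \cite[Section 3]{Leary}). Its fundamental group is torsion-free, so connected graphs are good: they map $\pi_1$-injectively to wedges of copies of $H$. The following device is due to Baumslag, Dyer and Heller \cite{BDH}.

\begin{lem}\label{double}
Let $A=A_1\cup A_2$, where $A_1$, $A_2$ and $A_0=A_1\cap A_2$ are connected and aspherical, and $A_0$ is $\pi_1$-injective in $A_1$ and $A_2$. Suppose that some map from $A$ to an acyclic aspherical complex $U$ is $\pi_1$-injective on $A_1$ and on $A_2$. Then $A$ is good.
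\end{lem}

\begin{proof}
By Whitehead's theorem on $\pi_1$-injective unions, $A$ is aspherical, and so is the double mapping cylinder $U'$ of $U\leftarrow A_0\to A_0\times H$. By Mayer--Vietoris, $U'$ is acyclic. Take $1\neq h\in\pi_1H$. By the normal form theorem, $\pi_1U$ and $h(\pi_1U)h^{-1}$ generate a copy of $\pi_1U*_{\pi_1A_0}\pi_1U$ in $\pi_1U'$. This amalgam contains $\pi_1A$.
\end{proof}

Parts (1) and (2) of the next lemma are the finite Kan--Thurston construction \cite{KT,BDH,Maunder}. We add extra factors to obtain (3).

\begin{lem}\label{kt}
Let $K*o$ be the cone on a finite simplicial complex $K$. There is a complex $T(K*o)$ with a subcomplex $T(K')$ for each subcomplex $K'\subset K*o$, respecting unions and intersections, such that:
\begin{enumerate}
\item $T(K')=K'$ if $\dim K'\leq1$, and $T(\sigma)$ is acyclic for every simplex $\sigma$;
\item if $K'\subset K''$ are connected, then $T(K')$ is aspherical and $\pi_1$-injective in $T(K'')$; and
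\item for each simplex $\varphi$ of $K$ there is a retraction $r_\varphi:T(K*o)\to T(\varphi*o)$ that sends $T(\sigma)$ to $o$ whenever $\sigma\cap\varphi=\emptyset$.
\end{enumerate}
\end{lem}

\begin{proof}
We allow $\varphi=\emptyset$, with $\emptyset*o=o$. On the $1$-skeleton let $r_\varphi$ be the simplicial map that fixes the vertices of $\varphi$ and sends all other vertices to $o$. Add the remaining simplices in order of dimension, taking first, in each dimension, those that contain $o$. If $K'$ is the part already treated, we maintain (1), (2), and the following conditions:
\begin{itemize}
\item $T(K')$ is good;
\item $r_\varphi$ is a PL retraction of $T(K')$ onto $T(K'\cap(\varphi*o))$; and
\item the restriction of $r_\varphi$ to $T(\sigma)$ depends only on $\sigma\cap\varphi$.
\end{itemize}

Let $\sigma$ be the next simplex, and let $j:T(K')\to U$ be a $\pi_1$-injective PL map to an acyclic aspherical complex. Consider the faces $\varphi$ of $\sigma\cap K$ with $\sigma\not\subset\varphi*o$. By our ordering, each such $\varphi*o$ belongs to $K'$. Taking the product over these faces, we get a $\pi_1$-injective map
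$$J=(j,(r_\varphi)_\varphi):T(K')\to U\times\prod_\varphi T(\varphi*o)$$
with acyclic aspherical target. Let $T(\sigma)$ be the mapping cylinder of $J|T(\partial\sigma)$. Then $T(\partial\sigma)$ is $\pi_1$-injective in $T(\sigma)$. Hence (2) persists, by Whitehead's theorem and induction on the number of simplices of $K''$.

Extend $J$ over $T(\sigma)$ by the retraction of the cylinder. It is $\pi_1$-injective on both $T(K')$ and $T(\sigma)$, so their union is good by Lemma \ref{double}. Finally, for arbitrary $\varphi$, extend $r_\varphi$ over $T(\sigma)$ by the identity if $\sigma\subset\varphi*o$, and by the $(\sigma\cap\varphi)$-coordinate of $J$ otherwise.
\end{proof}

Let $A$ and $Q$ be pointed acyclic complexes with $\Pi=\pi_1Q$ finite. Let $\Pi$ permute the factors of $A^\Pi$ by translation, and define
$$A\wr Q=(\widetilde Q\times A^\Pi)/\Pi .$$
This is a bundle over $Q$ with acyclic fiber, so it is acyclic. Its fundamental group is $(\pi_1A)^\Pi\rtimes\Pi$, and it is functorial in $A$. The diagonal of $A^\Pi$ gives a $\pi_1$-injective subcomplex $Q\times A$. We call $Q\times*$ the \emph{section} and $*\times A$ the \emph{diagonal}. The following observation is familiar (cf. \cite[Section 4]{Leary}).

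\begin{lem}\label{wreath}
The normal closure of any nontrivial element of $\Pi$ contains $(\pi_1A)^\Pi$.
\end{lem}

\begin{proof}
In the quotient, each factor $\pi_1A$ is identified with a different factor, with which it commutes. Its image is therefore abelian. It is also perfect, so it is trivial.
\end{proof}

Let $P$ be a spine of the punctured Poincar\'e homology sphere. It is acyclic, with finite nontrivial fundamental group. Let $K$ be a triangulation of $M$ of mesh at most $\mu$. For each simplex $\sigma$ of dimension at least $2$, choose a vertex $v_\sigma$ as the base point of $T(\sigma)$. Put
$$W_\sigma=T(\sigma)\wr(P\times P),\qquad W=T(K)\cup\bigcup_\sigma W_\sigma,$$
where $W_\sigma$ is attached along its diagonal $T(\sigma)$. The two factors of the section $P\times P$ are the \emph{ports} $P^1_\sigma$ and $P^2_\sigma$. They meet each other, and $T(\sigma)$, only at $v_\sigma$. Extend the identity of $K^{(1)}$ to a map $t:W\to M$ that sends $T(\sigma)$ and $W_\sigma$ into $\sigma$, and sends both ports to $v_\sigma$.

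Suppose that a complex is the union of subcomplexes $A$ and $B_k$, where the sets $B_k-A$ are disjoint. A PL map of a compact surface into it is in \emph{good position} if there are disjoint compact subsurfaces $Q_k$, mapped into $B_k$, such that the closure of their complement is mapped into $A$. Every map can be approximated by one in good position. To see this, make it transverse to the frontier of a thin regular neighborhood of $A$, and then collapse that neighborhood onto $A$.

\begin{lem}[Compression Lemma]\label{compress}
There is a constant $c'$, depending only on $n$, with the following property. Let $\Sigma\subset S^2$ be a compact surface and let $\Phi:\Sigma\to W$ be a map. Then there are a compact surface $\Sigma'\subset\Sigma$ and a PL map $\Phi':\Sigma'\to K^{(1)}$ such that:
\begin{enumerate}
\item $\Phi'$ is within $c'\mu$ of $t\Phi|\Sigma'$; and
\item every point of $\overline{\Sigma-\Sigma'}$ is joined to $\partial\Sigma$ by a path whose $t\Phi$-image has diameter at most $c'\mu$.
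\end{enumerate}
\end{lem}

\begin{proof}
We first prove a claim. \emph{If $\Phi$ is PL and maps a circle $\gamma\subset\Sigma$ to an essential loop of $T(\sigma)$, then $\gamma$ is joined to $\partial\Sigma$ by a path whose $t\Phi$-image has diameter at most $3\mu$.}

Define $r:W\to T(\sigma*o)\wr(P\times P)$ as follows. On $T(K)$ it is $r_\sigma$, followed by the inclusion of the diagonal. On $W_\tau$ it is induced by $r_\sigma|T(\tau)$ if $\tau$ meets $\sigma$, and is constant otherwise. Then $r$ is $\pi_1$-injective on $T(\sigma)$. It is constant outside the union $W'$ of the $T(\tau)$ and $W_\tau$ with $\tau\cap\sigma\neq\emptyset$. Let $Q$ be the component of $\Phi^{-1}(W')$ that contains $\gamma$. If $Q$ missed $\partial\Sigma$, then $r\Phi|Q$ would extend over $S^2$ by a constant, and $r\Phi|\gamma$ would be inessential. So $Q$ meets $\partial\Sigma$, which proves the claim.

Now descend through the filtration
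$$W\supset T(K)\supset T(K^{(n-1)})\supset\dots\supset K^{(1)}.$$
Each term is obtained from the next by attaching pieces $B$ along connected subcomplexes $B_0$, where $(B,B_0)$ is $(W_\sigma,T(\sigma))$ or $(T(\sigma),T(\partial\sigma))$. Put the current map in good position, and let $Q$ be a component of the subsurface mapped into $B$.

If $Q$ misses the boundary of the current surface and all its boundary circles are inessential in $B_0$, redefine the map on $Q$ to have image in $B_0$. Otherwise delete $Q$. In the second case $Q$ meets the current boundary, or is joined to it as in the claim, because $B_0$ is $\pi_1$-injective in $T(\sigma)$. Each of the $n$ steps changes the composite with $t$ by at most $2\mu$. So (1) and (2) follow by induction.
\end{proof}

\section{Refinement Theorem}\label{refsec}

In this section we state the inductive step and carry out its construction. Let $Y$ be $S^2$ or $M$.

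\begin{defn}
A map $q:M\to Y$ is \emph{$\delta$-torsion} if for all $y\in Y$ and $0<r\leq10\delta$:
\begin{enumerate}
\item any two points of $q^{-1}B(y,r)$ are joined by a path in $q^{-1}B(y,r+\delta)$; and
\item every loop in $q^{-1}B(y,r)$ is a product of elements of finite order in $\pi_1(q^{-1}B(y,r+\delta))$.
\end{enumerate}
\end{defn}

For small $\delta$, the projection $\pr$ is $\delta$-torsion.

\begin{thm}[Refinement Theorem]\label{refine}
There is a constant $c_0\geq1$ with the following property. Let $q:M\to Y$ be a $\delta$-torsion surjection and let $C\subset Y$. Then there are a graph $\Gamma\subset M$, which is the union of compact subgraphs $\Gamma^1$ and $\Gamma^2$, and closed sets $\Omega^i\subset M-\Gamma^i$ $(i=1,2)$, such that $q(\Gamma^1\cap\Gamma^2)$ is $\delta$-dense in $Y$. Moreover, for every sufficiently small $\delta'>0$ there is a $\delta'$-torsion map $q':M\to M$ with the following properties.
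\begin{enumerate}
\item[(a)] There is a homotopy from the identity to $q'$ whose tracks have $q$-images of diameter less than $c_0\delta$.
\item[(b)] For any maps $u_0:I\to M$ and $u_1,u_2:D^2\to M$ there are maps $u_j'$ into $M$, with the same domains, such that $d(qq'u_j',qu_j)<c_0\delta$ and
$$q'u_0'(I)\subset B(\Gamma,\delta'),\qquad q'u_i'(D^2)\subset B(\Omega^i,\delta')\quad(i=1,2).$$
\item[(c)] Put $C'=(\Omega^1\cup\Omega^2)\cap q^{-1}B(C,10\delta)$. Suppose that $f_1',f_2':S^2\to M$ have nonzero degree and that $(q'f_1',q'f_2')$ has a $\delta'$-layering $s'$ over $C'$. Then there are $f_1,f_2:S^2\to M$ of nonzero degree such that $(qf_1,qf_2)$ has a $\delta$-layering $s$ over $C$. Each value of $s$ at a pair over $y\in C$ is a value of $s'$ at a pair over some $y'\in C'$ with $d(q(y'),y)<10\delta$.
\end{enumerate}
\end{thm}

Part (c) is proved in Section \ref{tools}. We prove the rest here.

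\subsection*{The graphs}
Let $\Gamma=\Gamma^0$ be the $1$-skeleton of a smooth triangulation of $M$ whose simplices have $q$-images of diameter less than $\delta/100$. Choose $\eta>0$ so that $B(\Gamma,2\eta)$ misses the dual $(n-2)$-skeleton, and so that sets of diameter at most $\eta$ have $q$-images of diameter less than $\delta/100$.

Subdivide $\Gamma$ into edges of diameter much smaller than $\eta/100$. Let $\Gamma^2$ be the union of the closed middle thirds of these edges, and let $\Gamma^1=\overline{\Gamma-\Gamma^2}$. Each $\Gamma^i$ $(i=1,2)$ is a disjoint union of small trees. Using simplicial neighborhoods in fine derived subdivisions, choose regular neighborhoods $O^j\subset\Int\hO^j$ of $\Gamma^j$ $(j=0,1,2)$ such that:
\begin{itemize}
\item $O^0=O^1\cup O^2$, $\hO^0=\hO^1\cup\hO^2$, and $\pr(\hO^0)\neq S^2$;
\item the components of $\hO^1$ and $\hO^2$ are balls of diameter less than $\eta/100$;
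\item each ball of $\hO^2$ meets exactly two balls of $\hO^1$, and the union of the three is a ball; and
\item there are retractions of $M-\Gamma^j$ onto $\Omega^j=M-\Int O^j$, and a self-map of $M$ retracting $\hO^0$ onto $\Gamma$, all moving points less than $\eta/100$.
\end{itemize}

Let $\delta'$ be given, with $100\delta'$ less than the injectivity radius of $M$. Let $c$ be the constant of Lemma \ref{hubs} below, which depends only on $n$. Choose a triangulation $K$ of mesh at most $\mu$ in which all the graphs and regular neighborhoods above are subcomplexes. We take $\mu$ so small that $10(c+3)\mu$ is less than $\delta'$, $\eta$, and each distance $d(O^j,M-\hO^j)$. Form $t:W\to M$ from $K$.

\subsection*{Joints and legs}
Let $L$ be a large integer, to be specified in Lemma \ref{signs}. An edge path of $K$ is \emph{admissible} if it has at most $L$ edges and its $q$-image has diameter at most $20\delta$. For $\dim\sigma\geq2$ and $i=1,2$, let $\cA^i_\sigma$ consist of the constant path at $v_\sigma$ together with:
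\begin{itemize}
\item all admissible paths starting at $v_\sigma$, if $d(v_\sigma,\Gamma)<\eta$; or
\item all admissible paths in $\Omega^i$ starting at $v_\sigma$, if $d(v_\sigma,\Gamma)\geq\eta$.
\end{itemize}
Parametrize these paths on $I$ so that they are constant on $[1/2,1]$.

The \emph{joint} $Z^i_\sigma$ is the product of copies of $P\wr P$, one for each $\alpha\in\cA^i_\sigma$. Embed $P$ in $Z^i_\sigma$ by mapping it to the diagonal of every factor at once. Attach the joint to $W$ by identifying this copy of $P$ with the port $P^i_\sigma$.

Let $P_\alpha\subset Z^i_\sigma$ be the section of the $\alpha$-th factor, with all other coordinates at the base point. The \emph{leg} of $\alpha$ is the cone $(P\times I)/(P\times1)$. Attach it by identifying $P\times0$ with $P_\alpha$, and $(*,u)$ with $\alpha(u)\in K^{(1)}$ for all $u\in I$.

Let $\cN$ be the union of $W$ with all joints and legs. Extend $t$ to $\psi:\cN\to M$ by sending $Z^i_\sigma$ to $v_\sigma$, and by sending the point $(p,u)$ of the leg of $\alpha$ to $\alpha(u)$.

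By Lemma \ref{wreath}, the legs attached to $Z^i_\sigma$ kill its fundamental group, and hence that of the port $P^i_\sigma$. By the same lemma, killing either port kills $\pi_1T(\sigma)$, and killing both ports kills $\pi_1W_\sigma$.

\begin{lem}\label{equiv}
There is a map $\xi:M\to\cN$ with homotopies $\psi\xi\simeq\mathrm{id}$ and $\xi\psi\simeq\mathrm{id}$ whose tracks have diameter at most an absolute constant times $\delta$, measured by $q$ and $q\psi$ respectively.
\end{lem}

\begin{proof}
Form $\cN^\flat$ in the same way as $\cN$, but without gluing the lines $*\times I$ to $K^{(1)}$. Define $\psi^\flat:\cN^\flat\to M$ like $\psi$, except that the legs at $Z^i_\sigma$ are sent to $v_\sigma$. Let $\cN^\flat_\sigma$ be the union of $T(\sigma)$ with the complexes $W_\tau$, the joints and the legs belonging to faces $\tau$ of $\sigma$. It is acyclic by Mayer--Vietoris, and simply connected by the preceding paragraph. So it is contractible. Induction over the simplices now gives a homotopy inverse $\xi^\flat$ of $\psi^\flat$, with all maps and homotopies carried by the sets $\sigma$ and $\cN^\flat_\sigma$.

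Let $\lambda:\cN^\flat\to\cN$ be the quotient map. Define $\lambda':\cN\to\cN^\flat$ to be the identity on $W$ and on the joints. Extend it over each leg by factoring through the contractible wedge of that cone with the parameter interval of $\alpha$. Then $\lambda\lambda'$ and $\lambda'\lambda$ are homotopic to the identity, by homotopies that move each leg only within the union of that leg and its path. Also $\psi\lambda\simeq\psi^\flat$ by sliding along these paths. Put $\xi=\lambda\xi^\flat$. Every map and homotopy used here changes positions in $Y$ by at most $50\delta$, and a bounded number of them are combined.
\end{proof}

By Theorem \ref{uv}, applied with $p=q\psi$, the map $\xi$ is homotopic to a $UV^1$ map $g:M\to\cN$, with control a constant times $\delta$. Define
$$q'=\psi g.$$
Then (a) holds for a suitable constant $c_0$, which we take to be at least $30$.

\begin{lem}
The map $q'$ is $\delta'$-torsion.
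\end{lem}

\begin{proof}
Since $g$ is $UV^1$, it suffices to verify the two conditions for $\psi$. For a connected subcomplex $K'\subset K$, let $\cN[K']$ be the union of $T(K')$, the complexes $W_\sigma$ and $Z^i_\sigma$ with $\sigma\in K'$, and the parts of all legs that $\psi$ maps into $K'$. It is connected, and $\psi(\cN[K'])\subset K'$.

The groups $\pi_1P$ and $\pi_1Z^i_\sigma$ are finite, and $\pi_1W_\sigma$ is generated by torsion by Lemma \ref{wreath}. So by van Kampen's theorem, modulo the normal subgroup generated by torsion, every loop of $\cN[K']$ is an edge loop of $K'$, and the boundary of every $2$-simplex of $K'$ is trivial.

Let $r\leq10\delta'$. Let $K'$ and $K''$ be the unions of the closed simplices that meet $B(y,r)$ and $B(y,r+2\mu)$, respectively. Then
$$\psi^{-1}B(y,r)\subset\cN[K']\subset\cN[K'']\subset\psi^{-1}B(y,r+\delta').$$
Since $K'$ is connected and null-homotopic in $K''$, both conditions follow.
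\end{proof}

\begin{proof}[Proof of Theorem \ref{refine}(b)]
Push $u_0$ into $\Gamma\subset K^{(1)}\subset\cN$. For $i=1,2$, move $u_i$ off $\Gamma$, and then push it into the dual $(n-2)$-skeleton, within the simplices of the original triangulation. Take a simplicial approximation in $K$. Its image is at distance more than $\eta$ from $\Gamma$, so it lies in $\Omega^i$.

We lift this map to $\cN$. The part that maps into $K^{(1)}$ is left unchanged. If a triangle is mapped onto $\sigma$, replace the map on it by a null-homotopy of $\partial\sigma$ in the union of $W_\sigma$, the joint $Z^i_\sigma$, and the legs of that joint. Only the $i$-th joints are used. Hence $\psi$ carries the lift into $\Omega^i$, and its composite with $q\psi$ is within $21\delta$ of $qu_i$. Finally, lift all three maps approximately through $g$.
\end{proof}

\section{Tools for Comparing Spheres}\label{tools}

We keep the notation of Section \ref{refsec}. Let $\cN^-$ be the union of $W$ and the legs. Let $\kappa:\cN^-\to W$ be the retraction that sends each leg onto its path, so that $t\kappa=\psi|\cN^-$. The joint $Z^i_\sigma$ meets $\cN^-$ in the wedge of $P^i_\sigma$ with the sections $P_\alpha$, and $\kappa$ retracts this wedge onto $P^i_\sigma$.

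\begin{defn}
Let $F:S^2\to\cN$ be in good position with respect to $\cN^-$ and the joints. A component $h$ of the subsurface mapped into $Z^i_\sigma$ is a \emph{hub of type $i$} if $\kappa F$ maps some boundary circle of $h$ to an essential loop of $P^i_\sigma$. We then put $v(h)=v_\sigma$ and $\cA(h)=\cA^i_\sigma$.

A path $\omega$ in $S^2$ \emph{follows} a path $\alpha$ in $M$ if $d(\psi F\omega,\alpha u)\leq\mu$ for some map $u:I\to I$ that fixes $0$ and $1$. An \emph{arm} of $h$ along $\alpha$ is a path that starts in $h$ and follows $\alpha$. Its endpoint is its \emph{tip}.
\end{defn}

Note that $\psi F(h)=v(h)$.

\begin{lem}\label{arms}
A hub $h$ has an arm along every $\alpha\in\cA(h)$.
\end{lem}

\begin{proof}
Let $h$ map into $Z^i_\sigma$. Define $\theta:\cN\to P\wr P$ as follows:
\begin{itemize}
\item on $Z^i_\sigma$, it is the projection to the $\alpha$-th factor;
\item on $W_\sigma$, it is the projection to the $i$-th factor of the base $P\times P$, followed by the inclusion of the diagonal;
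\item on the leg of $\alpha$, it sends $(p,u)$, for $u<1$, to the point $p$ of the section; and
\item everywhere else, it takes the base point $*$ as its value.
\end{itemize}
These definitions agree on the overlaps, and $\theta$ is continuous except at the apex of this leg. The set $O=\{\theta\neq*\}$ is open and misses $T(K)$. The leg coordinate $u$, extended by zero, is a continuous function on $O$, and $\psi$ is within $\mu$ of $\alpha u$ there. Moreover, $\theta$ is continuous on the closure of $O\cap\{u<1/2\}$.

Let $\gamma$ be a boundary circle of $h$ on which $\kappa F$ is essential. The loop $\theta F|\gamma$ lies in the $\pi_1$-injective subcomplex $P\times P$ of $P\wr P$, and its diagonal coordinate is $\kappa F|\gamma$. Hence it is essential.

Let $V$ be the union of the components of $F^{-1}(O)$ that meet $\gamma$. Suppose that $uF<1/2$ on $V$. Then the function equal to $\theta F$ on $V$ and to $*$ elsewhere is a continuous extension of $\theta F|\gamma$ over $S^2$, which is impossible. So $V$ contains a path from $\gamma$ to a point where $uF=1/2$. Since $\alpha$ is constant on $[1/2,1]$, this path is an arm, after a pause at its end.
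\end{proof}

Two hubs of $F$ are \emph{adjacent} if they are joined by a path whose $\psi F$-image has diameter at most $c\mu$, where $c$ is the following constant.

\begin{lem}\label{hubs}
There is a constant $c$, depending only on $n$, with the following property. If $\psi F$ has nonzero degree, then there are a map $f:S^2\to M$ of nonzero degree and a function $x\mapsto h(x)$ from $S^2$ to the hubs of $F$ such that:
\begin{enumerate}
\item $d(f(x),v(h(x)))\leq c\mu$ for all $x$;
\item every point has a neighborhood on which any two values of $h$ are adjacent; and
\item $f$ is PL, and $f^{-1}(\hO^1)$ and $f^{-1}(\hO^2)$ are surfaces.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Sigma$ be the complement of the interiors of the hubs. Define $\Phi:\Sigma\to W$ to be $\kappa F$ outside the subsurfaces mapped into joints. On a component of such a subsurface that is not a hub, all boundary circles are inessential in the port, so we can extend $\Phi$ with values in the port. Then $t\Phi=\psi F|\Sigma$.

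Lemma \ref{compress} gives $\Phi':\Sigma'\to K^{(1)}$. Every point of $E=\overline{S^2-\Sigma'}$ is joined to a hub by a path whose $\psi F$-image has diameter at most $c'\mu$. Using the exponential map of $M$, extend $\Phi'$ to a map of $S^2$ within $c'\mu$ of $\psi F$. This extension has nonzero degree. Apply Lemma \ref{trim} to it, obtaining a map $f$ and a function $e$. Let $h(x)$ be a hub joined to $e(x)$ as above. Then (1) and (2) hold for a suitable $c$, and a small adjustment of $f$ gives (3).
\end{proof}

A hub of type $i$ need not have arms that enter $O^i$. The next lemma produces a single sphere on which we can walk around either $\hO^1$ or $\hO^2$, as the occasion requires.

\begin{lem}[Detour Lemma]\label{detour}
Let $f$ be as in Lemma \ref{hubs}. There are a map $f^*:S^2\to M$ of nonzero degree and a function $e:S^2\to S^2$ such that:
\begin{enumerate}
\item $fe(x)\notin\Int\hO^0$ and $d(f^*(x),fe(x))<\eta$ for all $x$; and
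\item every point has a neighborhood $V$ such that, for each $i=1,2$, any two points of $e(V)$ are joined by a path whose $f$-image misses $\Int\hO^i$ and has diameter less than $\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a point of $S^2-\pr(\hO^0)$. On each component of $S^2-f^{-1}(\hO^0)$, the map $\pr\circ f$ has a local degree over this point, and these degrees add up to the degree of $f$. Call two such components equivalent if no single component of $f^{-1}(\hO^1)$ or of $f^{-1}(\hO^2)$ separates them. Choose an equivalence class with nonzero total degree. Let $E$ be the closure of its union, and let $x_0$ be a point of that union.

If $A$ is a component of $f^{-1}(\hO^i)$, the complement of the component of $S^2-A$ containing $x_0$ is a closed disk. Call it a \emph{disk of type $i$}. It contains $A$, and $f$ maps its boundary into one ball of $\hO^i$. The set $E$ is the closure of the complement of all these disks. None of the disks contains $x_0$, so two of them with disjoint boundaries are disjoint or nested.

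Consider the disks that are maximal among the disks of both types. Those of the same type are disjoint. If two of different types meet, then their boundaries meet, and so do the corresponding balls. On each maximal disk of type $1$, redefine $f$, keeping it fixed on the boundary, to map into the corresponding ball. The boundary of a maximal disk of type $2$ is now mapped into the union of its ball and the two neighboring balls. Redefine the map on that disk to have image in this union.

The resulting map $f'$ agrees with $f$ on $E$ and sends all the disks into $\hO^0$. Its degree is therefore the total degree of the chosen class. For each maximal disk $D$, all points of $f'(D)$ are within $3\eta/100$ of all points of $f(\partial D)$.

Follow $f'$ by the self-map of $M$ that retracts $\hO^0$ onto $\Gamma$, taking all maps to be PL, and apply Lemma \ref{trim}. This gives $f^*$ and $e:S^2\to E$ satisfying (1). For small $V$, any two points of $e(V)$ are joined by a PL path $\omega$ whose $f'$-image has diameter at most $7\eta/100$.

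Remove from $\omega$ the interiors of the maximal disks, and add the boundaries of all maximal disks that $\omega$ meets. Since maximal disks that meet have boundaries that meet, the result is connected. So it contains a path with the same endpoints, and the $f$-image of this path has diameter at most $13\eta/100$. Now fix $i$. The disks that are maximal among those of type $i$ are disjoint, and they cover $f^{-1}(\hO^i)$. Reroute the path around each of them, along its boundary. This gives (2).
\end{proof}

We now compare two spheres. Let $F_1,F_2:S^2\to\cN$ be in good position, and let $s'$ be a $(\delta'/2)$-layering of $(\psi F_1,\psi F_2)$ over $C'$.

\begin{defn}
For $j=0,1,2$, a hub $h$ is \emph{$j$-ready} if $v(h)$ is within $c\mu$ of $M-\Int\hO^j$ and $\cA(h)$ contains every admissible path in $\Omega^j$ that starts at $v(h)$. It is \emph{near} $y\in Y$ if $q(v(h))\in B(y,2\delta)$.
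\end{defn}

\begin{lem}[Sign Lemma]\label{signs}
The integer $L$ can be chosen, independently of $F_1$, $F_2$ and $s'$, so that the following holds. Whenever $h$ and $h'$ are $j$-ready hubs of $F_1$ and $F_2$ near a common point of $C$, there is a sign $\langle h,h'\rangle_j$ such that:
\begin{enumerate}
\item $\langle h,h'\rangle_j$ is a value of $s'$ at a pair over $v(h')\in C'$;
\item $\langle h,h'\rangle_0=\langle h,h'\rangle_j$ when both are defined;
\item among $j$-ready hubs near one point of $C$, the sign does not change when $h$ or $h'$ is replaced by an adjacent hub; and
\item among $j$-ready hubs near one point of $C$, the pattern \eqref{alt} does not occur.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Omega^j(y,r)$ be the union of the simplices of $K$ in $\Omega^j$ that $q$ maps into $B(y,r)$. Removing $\Gamma^j$ from an open subset of $M$ changes neither $\pi_0$ nor $\pi_1$. Since $q$ is $\delta$-torsion, the retraction onto $\Omega^j$ shows that for every $y\in Y$:
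\begin{itemize}
\item[(i)] any two vertices of $\Omega^j(y,4\delta)$ are joined by an edge path in $\Omega^j(y,6\delta)$; and
\item[(ii)] every loop in $\Omega^j(y,8\delta)$ is a product of elements of finite order in $\pi_1\Omega^j(y,10\delta)$.
\end{itemize}

Fix $y\in C$, and let $h,h'$ be $j$-ready hubs near $y$, with vertices $v,v'$. In Steps 1--3 all edge paths lie in $\Omega^j(y,10\delta)\subset C'$. We assume for now that each path we use has at most $L$ edges. The required arms then exist by Lemma \ref{arms}, and all the pairs we consider lie in the domain of $s'$. Fix one arm along each path. Write $a_\alpha$ and $b_\beta$ for the tips of the arms of $h$ and $h'$, and $a,b$ for arbitrary points of $h,h'$.

\medskip\noindent\textbf{Step 1: The sign of a path.}
For an edge path $\gamma$ from $v$ to $v'$, put $\langle\gamma\rangle=s'(a_\gamma,b)$. Let $\alpha$ be an edge path starting at $v$. Going backward along the arm for $\alpha$, across $h$, and out along the arm for $\gamma$, we follow $\alpha^{-1}\gamma$. So does the reverse of the arm of $h'$ along $\gamma^{-1}\alpha$. Since $s'$ is locally constant, Lemma \ref{climb} gives
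$$s'(a_\alpha,b_{\gamma^{-1}\alpha})=\langle\gamma\rangle .$$
Omitting $\alpha$ gives $s'(a,b_{\gamma^{-1}})=\langle\gamma\rangle$. By symmetry, $s'(a_{\gamma\beta},b_\beta)=\langle\gamma\rangle$ for each edge path $\beta$ starting at $v'$. We restate these identities as follows.

\smallskip
$(*)$ \emph{Let $J$ be an edge path with a marked visit to $v$ and a marked visit to $v'$. Take the arms of $h$ and $h'$ that run from these visits back along $J$ to its initial vertex. The value of $s'$ at their tips is $\langle\gamma\rangle$, where $\gamma$ is the part of $J$ between the two visits, directed from $v$ to $v'$.}

\medskip\noindent\textbf{Step 2: Homotopy.}
Let $\hat h$ be a $j$-ready hub equal or adjacent to $h$, and let $\hat a\in\hat h$. Let $\hat\gamma$ be an edge path from $v(\hat h)$ to $v'$ which, suitably parametrized, stays within $(c+3)\mu$ of $\gamma$. Then
\begin{equation}\label{close}
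s'(a_\gamma,b)=s'(a,b_{\hat\gamma^{-1}})=s'(\hat a,b_{\hat\gamma^{-1}}).
\end{equation}
The first equality follows from Lemma \ref{climb}, and the second from adjacency. Thus $\langle\gamma\rangle$, computed for $h$, equals $\langle\hat\gamma\rangle$, computed for $\hat h$. Taking $\hat h=h$, we see that $\langle\gamma\rangle$ is unchanged by an elementary homotopy of edge paths.

\medskip\noindent\textbf{Step 3: Torsion.}
Let $\zeta$ be an edge loop at $v'$ of finite order $m$ in $\pi_1\Omega^j(y,10\delta)$. Consider $J=(\gamma\zeta\gamma^{-1})^m$. For $0\leq k<m$, mark the visits to $v$ and $v'$ at the two ends of the initial $\gamma$ in the $k$-th block. Let $a_k$ and $b_k$ be the corresponding tips in $(*)$. All pairs $(a_k,b_l)$ lie over $v$. By $(*)$ and Step 2,
$$s'(a_k,b_l)=\langle\gamma\zeta^{\,l-k}\rangle,$$
and this depends only on $l-k$ modulo $m$. Hence the sets $\{l:s'(a_k,b_l)=1\}$ are translates of each other in $\mathbb Z/m$, and have the same size. Any two of them are nested, because \eqref{alt} is excluded. So they are all equal, and $\langle\gamma\zeta\rangle=\langle\gamma\rangle$.

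\medskip\noindent\textbf{Step 4: The choice of $L$.}
Let $\ell$ be the number of vertices of $K$. Call an edge path \emph{standard for $(j,y)$} if it lies in $\Omega^j(y,8\delta)$ and has at most $4\ell$ edges. By (ii), two standard paths with the same endpoints are related by finitely many homotopies and multiplications by loops of finite order. So by Steps 2 and 3 they have the same sign.

This deduction uses finitely many edge paths. They depend only on the two standard paths and on the complex $\Omega^j(y,10\delta)$, and not on the hubs or the spheres. There are only finitely many such data. Fix a deduction for each, and let $L\geq4\ell$ exceed the lengths of all paths that occur.

\medskip
Define $\langle h,h'\rangle_j=\langle\gamma\rangle$ for any standard path $\gamma$ from $v$ to $v'$. By (i), there is a simple edge path from $v$ to $v'$ in $\Omega^j(q(v),6\delta)$. It is standard for every $y$ that both hubs are near, so the definition does not depend on $y$.

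Statement (1) holds by definition, and (2) holds because $\Omega^0\subset\Omega^j$. The vertices of two adjacent $j$-ready hubs are joined by a simple edge path of diameter at most $(c+2)\mu$, which lies in $\Omega^j$ by the choice of $\mu$. Prefixing it to a simple standard path and applying \eqref{close} gives (3) for $h$. The argument for $h'$ is symmetric. For (4), use (i) to choose a standard path $J$ through the four vertices. By $(*)$, the four signs are the values of $s'$ on pairs formed from four tips, one for each hub. These pairs all lie over the initial vertex of $J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{refine}(c)]
For $k=1,2$, let $F_k$ be a map in good position close to $gf_k'$. Then $\psi F_k$ has nonzero degree, and $s'$ restricts to a $(\delta'/2)$-layering of $(\psi F_1,\psi F_2)$ over $C'$. Apply Lemma \ref{hubs} to $F_k$, obtaining a hub function $h_k$. Then apply Lemma \ref{detour}, obtaining a map $f_k$ of nonzero degree and a function $e_k$. Put $H_k=h_ke_k$. Each hub $H_k(x)$ is $0$-ready, and it is also $i$-ready, where $i$ is its type.

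If $(a,b)$ lies over $y\in C$ for the maps $(qf_1,qf_2)$, then $H_1(a)$ and $H_2(b)$ are near $y$. Define
$$s(a,b)=\langle H_1(a),H_2(b)\rangle_0 .$$
By parts (4) and (1) of Lemma \ref{signs}, the pattern \eqref{alt} does not occur, and the last assertion of (c) holds. It remains to show that $s$ is locally constant.

Let $\hat a$ be close to $a$, and let $i$ be the type of $h'=H_2(b)$. Join $e_1(a)$ to $e_1(\hat a)$ by a path as in Lemma \ref{detour}(2), for this $i$. The values of $h_1$ along the path give a finite chain of successively adjacent hubs from $H_1(a)$ to $H_1(\hat a)$. All are near $y$, and their vertices are within $c\mu$ of $M-\Int\hO^i$.

Consider two successive hubs of the chain. If both vertices are at distance less than $\eta$ from $\Gamma$, then both hubs have arms along all admissible paths, so both are $i$-ready. Otherwise both vertices lie outside $\hO^0$, and both hubs are $0$-ready. Since $h'$ is both $0$-ready and $i$-ready, parts (2) and (3) of Lemma \ref{signs} show that the sign against $h'$ is constant along the chain. Thus $s(\hat a,b)=s(a,b)$. The neighborhood of $a$ used here depends only on $a$ and $y$, and the same argument applies to the second variable.
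\end{proof}

\section{The Limit Space}

Put $c_1=100c_0$. Let $Y_0=C_0=S^2$, let $q_0=\pr$, and choose $\delta_0$ with $c_1\delta_0<1/10$. Let $Y_k=M$ for $k\geq1$. We apply the Refinement Theorem repeatedly. From $(q_{k-1},\delta_{k-1},C_{k-1})$ we obtain subsets $\Gamma_k,\Gamma^i_k,\Omega^i_k,C_k$ of $Y_k$, a number $\delta_k$, and a $\delta_k$-torsion map $q_k:Y_{k+1}\to Y_k$. The map $q_k$ is onto because it is homotopic to the identity.

Write $q_{j,k}=q_j\cdots q_{k-1}:Y_k\to Y_j$. Before choosing $\delta_k$, pick $\rho_k>0$ with $d(\Gamma^i_k,\Omega^i_k)>3\rho_k$ for $i=1,2$. Then take $\delta_k$ so small that $c_1\delta_k<\min(\rho_k,1/10)$ and, for all $A\subset Y_k$ and $j<k$,
\begin{equation}\label{small}
\operatorname{diam}A\leq c_1\delta_k\quad\Longrightarrow\quad\operatorname{diam}q_{j,k}(A)\leq2^{j-k}\delta_j .
\end{equation}

Let $X$ be the inverse limit of $(Y_k,q_k)$, with projections $p_k:X\to Y_k$. Then $\dim X\leq n$. By \eqref{small}, two points of $X$ whose $k$-th coordinates are within $c_1\delta_k$ are close in $X$, uniformly as $k\to\infty$.

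\begin{prop}\label{resolve}
There is a cell-like map $\pi:M\to X$ with $d(p_k\pi,q_k)\leq2c_0\delta_k$ for all $k$. In particular, $X$ is a generalized $n$-manifold.
\end{prop}

\begin{proof}
By Theorem \ref{refine}(a), $d(q_kq_{k+1},q_k)\leq c_0\delta_k$. So by \eqref{small}, the maps $q_{j,k}:M\to Y_j$ converge, as $k\to\infty$, to a surjection within $(c_0+1)\delta_j$ of $q_j$. These limits are compatible with the bonding maps, and they define a surjection $\pi$.

Let $A=\pi^{-1}(x)$. The homotopy from the identity to $q_{k+1}$ carries $A$ into the contractible ball $B(p_{k+1}(x),3c_0\delta_{k+1})$. The image of this ball under $q_k$ contains $p_k(x)$ and has diameter less than $\delta_k$. Hence $A$ is null-homotopic in $(p_k\pi)^{-1}B(p_k(x),6c_0\delta_k)$. For large $k$ this set lies in any given neighborhood of $A$.
\end{proof}

Define an open subset of $X$ by
$$U=\bigcup_{k\geq1}p_k^{-1}B(\Gamma^1_k\cap\Gamma^2_k,\rho_k).$$
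It is dense, because $p_k$ is onto and $q_{k-1}(\Gamma^1_k\cap\Gamma^2_k)$ is $\delta_{k-1}$-dense in $Y_{k-1}$. Let $\chi:S^2\to[-1,1]$ be the height function of the unit sphere.

\begin{thm}\label{force}
Let $w_1,w_2:S^2\to X$ be maps such that $p_0w_1$ and $p_0w_2$ have nonzero degree. Let $\tau_1,\tau_2:S^2\to\R$ be maps with $|\tau_1-\chi p_0w_1|<1/4$ and $|\tau_2|<1/4$. Then there are $a,b\in S^2$ such that
$$w_1(a)=w_2(b)\in X-U\quad\text{and}\quad\tau_1(a)=\tau_2(b).$$
\end{thm}

\begin{proof}
Suppose not. The hypotheses and the failure of the conclusion are open conditions. So we may assume that $w_i=\pi f_i$, where $f_i:S^2\to M$ has nonzero degree.

Call $y_0,\dots,y_k$ a \emph{chain} if $y_j\in C_j$ and $d(q_j(y_{j+1}),y_j)<10\delta_j$ for all relevant $j$. By the definition of the sets $C_j$, every point of $C_k$ ends a chain. By \eqref{small}, a chain satisfies $d(q_{j,k}(y_k),y_j)<11\delta_j$. Since $C_j\subset\Omega^1_j\cup\Omega^2_j$, it follows that
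\begin{equation}\label{far}
d(q_{j,k}(C_k),\Gamma^1_j\cap\Gamma^2_j)>2\rho_j\qquad(1\leq j<k).
\end{equation}

We claim that for large $k$ we have $\tau_1(a)\neq\tau_2(b)$ whenever $q_kf_1(a)$ and $q_kf_2(b)$ lie in a ball $B(y,\delta_k)$ with $y\in C_k$. For such a pair, both $p_jw_1(a)$ and $p_jw_2(b)$ are within $2^{j-k}\delta_j$ of $q_{j,k}(y)$. So a limit of counterexamples would satisfy $w_1(a)=w_2(b)$ and $\tau_1(a)=\tau_2(b)$, and \eqref{far} would give $w_1(a)\notin U$. This proves the claim.

For such a $k$, the sign of $\tau_1(a)-\tau_2(b)$ is a $\delta_k$-layering of $(q_kf_1,q_kf_2)$ over $C_k$. Apply Theorem \ref{refine}(c) $k$ times. We obtain maps $u_1,u_2:S^2\to S^2$ of nonzero degree and a $\delta_0$-layering $s$ of $(u_1,u_2)$ over all of $S^2$. Each value of $s$ over a point $y_0$ is the sign of $\tau_1(a)-\tau_2(b)$ at an original pair over the end $y_k$ of a chain. For this pair, $d(p_0w_1(a),y_0)<12\delta_0$. Consequently $s=1$ over the north pole and $s=-1$ over the south pole.

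Make $u_1$ and $u_2$ transverse to a meridian arc from pole to pole and to its endpoints, restricting $s$ to a $(\delta_0/2)$-layering. Since the degrees are nonzero, the preimage of the meridian under each map contains an arc that runs from a preimage of one pole to a preimage of the other. Lemma \ref{climb} now gives a connected set of pairs with $u_1(a)=u_2(b)$, containing a pair over each pole. This contradicts the local constancy of $s$.
\end{proof}

In contrast, intersections of disks can always be moved off a generic path.

\begin{prop}\label{triple}
Any maps $w_0:I\to X$ and $w_1,w_2:D^2\to X$ can be approximated by maps whose three images have no common point.
\end{prop}

\begin{proof}
Apply Theorem \ref{refine}(b), with $q=q_{k-1}$ and $q'=q_k$, to the maps $u_j=p_kw_j$. Put $w_j'=\pi u_j'$. Then $p_kw_j'$ is within $2c_0\delta_k$ of $q_ku_j'$. So $p_{k-1}w_j'$ is within $2c_0\delta_{k-1}$ of $p_{k-1}w_j$, and $w_j'$ is close to $w_j$ when $k$ is large.

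If $x$ were a common point of the three images, then $p_k(x)$ would be within $\rho_k$ of each of $\Gamma_k$, $\Omega^1_k$ and $\Omega^2_k$. This is impossible, because $\Gamma_k=\Gamma_k^1\cup\Gamma_k^2$ and $d(\Gamma^i_k,\Omega^i_k)>3\rho_k$.
\end{proof}

\section{Reducing the Singular Set}

We now change the resolution of $X$. The method of shrinking over one closed set at a time is standard (cf. \cite{CBL,Davbook}). Call a closed set $A\subset X$ \emph{removable} if any two maps $D^2\to X$ can be approximated by maps whose images have no common point in $A$.

\begin{lem}\label{shrink}
If $A$ is removable, then every cell-like map $M\to X$ can be approximated by cell-like maps that are one-to-one over $A$.
\end{lem}

\begin{proof}
Let $X_A$ be the quotient of $M$ by the point inverses over $A$. The given map factors as $M\to X_A\overset{p}{\to}X$, where both maps are cell-like and $p$ is one-to-one over $A$. The space $X_A$ is the union of $A$ and an open subset of $M$, so it is finite-dimensional. By Theorem \ref{edwards}, it suffices to show that $X_A$ has the disjoint disks property.

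Let $f_1,f_2:D^2\to X_A$ and $\varepsilon>0$ be given. Choose $\beta>0$ so that every set of diameter less than $\beta$ that meets $B(A,3\beta)$ has $p$-preimage of diameter less than $\varepsilon$. Since $A$ is removable and $p$ is cell-like, there are homotopies from $f_1,f_2$ to maps $g_1,g_2$ with no common image point in $A$, whose tracks have $p$-images of diameter less than $\beta$.

Cut off these homotopies so that they are completed where $pf_i$ is within $2\beta$ of $A$, and are stationary where $pf_i$ is outside $B(A,3\beta)$. The resulting maps are within $\varepsilon$ of $f_i$, and they agree with $g_i$ wherever they meet $A$. So their intersection lies in the $n$-manifold $X_A-A$, where general position removes it.
\end{proof}

\begin{prop}\label{thin}
The map $\pi$ can be approximated by cell-like maps $\pi':M\to X$ whose singular set has dimension at most $n-2$. Moreover, $\dim(X-U)\leq n-1$.
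\end{prop}

\begin{proof}
Fix a countable dense set of pairs of maps $D^2\to X$. For one such pair and an integer $m$, consider the paths $w$ for which the pair has $(1/m)$-approximations with no common point on $w(I)$. These paths form an open subset of $C(I,X)$, which is dense by Proposition \ref{triple}. By Baire's theorem, there is a dense sequence of paths $w_1,w_2,\dots$ with removable images.

The cell-like maps $M\to X$ form a complete metric space. Those whose point inverses over $w_l(I)$ have diameter less than $1/m$ form an open subset, which is dense by Lemma \ref{shrink}. So arbitrarily close to $\pi$ there is a cell-like map $\pi'$ that is one-to-one over every $w_l(I)$. Its singular set is the union of the closed sets
$$S_m=\{x:\operatorname{diam}(\pi')^{-1}(x)\geq1/m\},$$
each of which misses all the paths $w_l$.

Since these paths are dense and $X$ is an ANR, $H_0(V,V-S_m)=H_1(V,V-S_m)=0$ for every open $V\subset X$. By duality in the orientable generalized manifold $X$ (see \cite{Bredon}), $\check H^j_c(V\cap S_m)=0$ for $j\geq n-1$. Thus $S_m$ has cohomological dimension at most $n-2$. As $S_m$ is finite-dimensional, $\dim S_m\leq n-2$. The countable sum theorem gives the first assertion. The second follows in the same way, since the density of $U$ gives $H_0(V,V\cap U)=0$.
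\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\pi'$ close to $\pi$ as in Proposition \ref{thin}. Let $X'$ be the quotient of $M$ by the point inverses of $\pi'$ over $X-U$. Then $\pi'$ factors as $M\overset{\nu}{\to}X'\overset{p}{\to}X$, where $p$ is one-to-one over $X-U$. The singular set of $\nu$ has dimension at most $n-2$, and it lies in a closed set homeomorphic to $X-U$.

Let $w:S^2\to X'$ be the restriction of $\nu$ to $S^2\times\{\text{point}\}$. Then $p_0pw$ has degree one. Suppose that $X'\times\R$ is a manifold. Its dimension is at least $6$, so the maps $(w,\chi p_0pw)$ and $(w,0)$ can be approximated by maps with disjoint images. Their composites with $p\times\mathrm{id}$ have no common point over $X-U$, contrary to Theorem \ref{force}.

So there is $x\in X'$ such that $(x,0)$ has no Euclidean neighborhood in $X'\times\R$. Let $A$ be a small compact neighborhood of $x$. Since $p_0p\nu$ is close to $\pr$, the set $\nu^{-1}(A)$ lies in the product of an open hemisphere with $S^{n-2}$. Embed this product as an open subset of $\R^n$. Let $G$ consist of the point inverses of $\nu$ over $A$ and the remaining points of $\R^n$.

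Then $G$ is cell-like and upper semicontinuous. Its quotient is the union of $A$ and an open subset of $\R^n$, so it is finite-dimensional, and (1) holds. The quotient contains $\Int A$ as an open subset, which gives (3). The singular set has dimension at most $n-2$, and its closure has dimension at most $n-1$. If either dimension were smaller, the criteria of Section 2 would contradict (3). This proves (2).
\end{proof}

\begin{cor}
Let $n\geq5$, and consider cell-like decompositions of $n$-manifolds with finite-dimensional quotient. All $k$-dimensional decompositions yield codimension one manifold factors if and only if $k\leq n-3$. All closed $k$-dimensional decompositions do so if and only if $k\leq n-2$.
\end{cor}

\begin{proof}
Combine Theorem \ref{main} with the criteria of Section 2.
\end{proof}

\begin{cor}
For every $n\geq5$ there is a resolvable generalized $n$-manifold that is a manifold on a dense open set, but has none of the disjoint concordances, disjoint topographies, crinkled ribbons and fuzzy ribbons properties.
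\end{cor}

\begin{proof}
Take $\R^n/G$. The closure of its singular set has dimension $n-1$, so it is nowhere dense. Each of the listed properties would make $(\R^n/G)\times\R$ a manifold \cite{DHconc,HR}.
\end{proof}

\section{Epilogue}

For $n\geq5$, the dimension of the singular set cannot detect any more codimension one manifold factors than it was already known to detect. Our argument does not reach lower dimensions, because Theorems \ref{edwards} and \ref{uv} both require $n\geq5$. In dimension three there is a further obstacle: open subsets of $\R^3$ have torsion-free fundamental groups. We leave the following questions open.

\begin{que}
Does every $2$-dimensional cell-like decomposition of a $4$-manifold yield a codimension one manifold factor?
\end{que}

\begin{que}
Does every $1$-dimensional cell-like decomposition of a $3$-manifold yield a codimension one manifold factor?
\end{que}

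\begin{que}
Can the nondegenerate elements in Theorem \ref{main} be taken to be arcs?
\end{que}

\begin{thebibliography}{99}

\bibitem{BDH}
G. Baumslag, E. Dyer and A. Heller,
{\it The topology of discrete groups},
J. Pure Appl. Algebra {\bf 16} (1980), 1--47.

\bibitem{Bredon}
G. E. Bredon,
Sheaf Theory, 2nd ed., Graduate Texts in Mathematics 170, Springer, New York, 1997.

\bibitem{BFM}
J. Bryant, S. Ferry and W. Mio,
{\it $UV^k$-mappings on homology manifolds},
Algebr. Geom. Topol. {\bf 13} (2013), 2141--2170.

\bibitem{BFMW}
J. Bryant, S. Ferry, W. Mio and S. Weinberger,
{\it Topology of homology manifolds},
Ann. of Math. {\bf 143} (1996), 435--467.

\bibitem{CBL}
J. W. Cannon, J. L. Bryant and R. C. Lacher,
{\it The structure of generalized manifolds having nonmanifold set of trivial dimension},
Geometric Topology (Athens, Ga., 1977), Academic Press, New York, 1979, pp. 261--300.

\bibitem{Dav81}
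R. J. Daverman,
{\it Detecting the disjoint disks property},
Pacific J. Math. {\bf 93} (1981), 277--298.

\bibitem{Davbook}
R. J. Daverman,
Decompositions of Manifolds, Academic Press, Orlando, FL, 1986.

\bibitem{DHconc}
R. J. Daverman and D. M. Halverson,
{\it Path concordances as detectors of codimension-one manifold factors},
Geom. Topol. Monogr. {\bf 9} (2006), 7--15.

\bibitem{DH5}
R. J. Daverman and D. M. Halverson,
{\it The cell-like approximation theorem in dimension $n=5$},
Fund. Math. {\bf 197} (2007), 81--121.

\bibitem{DW}
R. J. Daverman and J. J. Walsh,
{\it A ghastly generalized $n$-manifold},
Illinois J. Math. {\bf 25} (1981), 555--576.

\bibitem{Edwards}
R. D. Edwards,
{\it The topology of manifolds and cell-like maps},
Proc. Int. Congr. Math. (Helsinki, 1978), Acad. Sci. Fennica, Helsinki, 1980, pp. 111--127.

\bibitem{HR}
D. M. Halverson and D. Repov\v s,
{\it Detecting codimension one manifold factors with topographical techniques},
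arXiv:0909.3166.

\bibitem{HRsurvey}
D. M. Halverson and D. Repov\v s,
{\it Survey on the Generalized R. L. Moore Problem},
arXiv:1201.3897.

\bibitem{HRconvex}
D. M. Halverson and D. Repov\v s,
{\it Decompositions of $\mathbb R^n$, $n\geq4$, into convex sets generate codimension 1 manifold factors},
arXiv:1304.6956.

\bibitem{HRpiece}
D. M. Halverson and D. Repov\v s,
{\it Detecting codimension one manifold factors with the piecewise disjoint arc-disk property and related properties},
arXiv:1309.1866.

\bibitem{KT}
D. M. Kan and W. P. Thurston,
{\it Every connected space has the homology of a $K(\pi,1)$},
Topology {\bf 15} (1976), 253--258.

\bibitem{Lacher}
R. C. Lacher,
{\it Cell-like mappings and their generalizations},
Bull. Amer. Math. Soc. {\bf 83} (1977), 495--552.

\bibitem{Leary}
I. J. Leary,
{\it A metric Kan--Thurston theorem},
J. Topol. {\bf 6} (2013), 251--284; arXiv:1009.1540.

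\bibitem{Maunder}
C. R. F. Maunder,
{\it A short proof of a theorem of Kan and Thurston},
Bull. London Math. Soc. {\bf 13} (1981), 325--327.

\bibitem{Whittaker}
J. V. Whittaker,
{\it A mountain-climbing problem},
Canad. J. Math. {\bf 18} (1966), 873--882.

\end{thebibliography}
\end{document}
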